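\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3.2cm]{geometry}

\def\cB{\mathcal{B}}
\def\cH{\mathcal{H}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\PP{\mathbb{P}}
\def\dd{\,\mathrm{d}}
\def\ii{\mathrm{i}}
\def\Gam{\mathrm{Gamma}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Shortest directed paths in bipolar orientations]{Shortest directed paths in bipolar orientations via minimal geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Borga and Gwynne recently proved that, in a Boltzmann bipolar-oriented triangulation with right boundary of length $m$, the length $D$ of a shortest directed path from the source to the sink is at most of order $m^{3/4}$. They left the matching lower bound open. We prove it, and we determine the limit law: $D^4/(4m^3)$ converges to an exponential variable. More generally, for all critical face-weights with exponential decay, and for large comparable boundary lengths $\ell$ and $m$, we show that $\kappa D^4(\ell^{-3}+m^{-3})$ converges to a Gamma variable of shape $2$, where only the constant $\kappa$ depends on the weights. The proof specializes a bijection on orientations with a marked path to certain minimal elements. This gives an exact expression for the law of $D$, in terms of orthogonal projections on harmonic polynomials along a curve with a corner.
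\end{abstract}

\maketitle

\section{Introduction}

Directed distances in random planar maps have recently been investigated by Borga and Gwynne~\cite{BG} for bipolar-oriented triangulations, and by Borga, Gwynne and Wang~\cite{BGW} for maps with a spanning tree, as discrete models for directed versions of the Liouville quantum gravity metric. A \emph{plane bipolar orientation} is a planar map whose edges are oriented acyclically, with a single source $s$ and a single sink $t$, both on the outer face. These objects are counted by the Baxter numbers. They are in bijection with Baxter permutations~\cite{BBF}, with non-intersecting triples of paths~\cite{FPS}, and with certain walks in the quadrant, called tandem walks~\cite{KMSW,BFR}. None of these encodings displays the length $D$ of a shortest directed path from $s$ to $t$.

For the infinite bipolar-oriented triangulation, it is shown in~\cite{BG} that the Busemann function of shortest directed paths rescales to a $4/3$-stable L\'evy process. Two bounds are deduced for Boltzmann triangulations with right boundary of length $m$ and a marked vertex on the left boundary. With probability close to $1$ for $A$ large, one has $D\leq Am^{3/4}$, and \emph{some} vertex of the right boundary is at directed distance at least $A^{-1}m^{3/4}$ from the source. Borga and Gwynne expect that the sink itself is that far, i.e., that $D\geq A^{-1}m^{3/4}$, and leave this open~\cite[Section~1.3.1]{BG}. They also propose to remove the marked vertex, and to consider other face-degree distributions.

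In this article, we answer these questions for $D$ by finding its limit law. For all critical weights on face-degrees with exponential decay, and for left and right boundary lengths $\ell,m$ going to infinity at comparable speeds, we prove (Theorem~\ref{theo:limit}) that
\[
\PP\Big(\kappa D^4\big(\ell^{-3}+m^{-3}\big)>y\Big)\longrightarrow(1+y)\,e^{-y}\qquad(y\geq0).
\]
The constant $\kappa$ is given by a conformal map, and equals $1/4$ for triangulations. When the left boundary is free, $\kappa D^4/m^3$ converges to an exponential variable, and it converges to a Gamma variable of shape $4/3$ if a vertex of the left boundary is marked (Corollary~\ref{coro:free}). To our knowledge, no limit law for $D$ was known in any of these models.

Our first step resembles the strategy used by Fusy and Humbert~\cite{FH} for generalized Tamari intervals. One takes a bijection on a larger family of oriented maps, in which each object of interest has a unique minimal representative. One then recognizes minimality by a forbidden pattern, and specializes the bijection. For us (Section~\ref{sec:min}) the larger family consists of bipolar orientations with a marked path, the bijection cuts along the path, and the minimal representatives are the leftmost geodesics. The specialization is a triangular factorization of the matrix that counts bipolar orientations by their two boundary lengths. The fact that a geodesic cuts a triangulation into conditionally independent pieces is already a key lemma in~\cite{BG}. What we exploit here is that the factorization is triangular, so that it determines the law of $D$.

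The two boundary lengths are tracked by the bijection with tandem walks~\cite{KMSW,FH}, and we deduce in Section~\ref{sec:gram} that our matrix is a Gram matrix of harmonic polynomials. The limit law is obtained in Section~\ref{sec:limit} by zooming in on a corner of the underlying curve. We do not rely on the results of~\cite{BG}.

\section{Bipolar orientations, and their Boltzmann distributions}\label{sec:def}

We recall from~\cite{FOR} that, in a plane bipolar orientation, the outgoing edges at a vertex are consecutive, and are thus ordered from left to right. The outer face is bounded by two directed paths from $s$ to $t$, the \emph{left} and \emph{right boundaries}, which may share vertices and edges. For $\ell,m\geq1$, we let $\cB_{\ell,m}$ be the set of plane bipolar orientations where these paths have $\ell$ and $m$ edges respectively. A \emph{geodesic} is a directed path from $s$ to $t$ of smallest length, and $D$ denotes this length.

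Throughout, we fix \emph{critical weights}, i.e., numbers $p>0$ and $p_0,p_1,\ldots\geq0$ such that
\begin{equation}\label{eq:crit}
p+\sum_{k\geq0}(k+1)p_k=1,\qquad \sum_{k\geq0}k(k+1)p_k=2p,\qquad \limsup_{k\to\infty}p_k^{1/k}<1.
\end{equation}
The weights are called \emph{bipartite} if $p_k=0$ for all odd $k$. For $B$ a plane bipolar orientation with $v(B)$ vertices, we set
\[
w(B)=p^{v(B)-1}\prod_{f\text{ inner face}}p_{\deg(f)-2},\qquad G_{\ell,m}=\sum_{B\in\cB_{\ell,m}}w(B).
\]
When $G_{\ell,m}>0$, the \emph{Boltzmann distribution} $\PP_{\ell,m}$ gives probability $w(B)/G_{\ell,m}$ to $B\in\cB_{\ell,m}$. The next two remarks give the main examples, and show that $G_{\ell,m}$ is finite.

\begin{remark}\label{rk:ex}
For $d\geq3$, taking $p=\frac{d-2}{d}$, $p_{d-2}=\frac{2}{d(d-1)}$ and all other weights zero gives $d$-angulations. For $d=3$, the Euler relation shows that an orientation with $n$ edges has weight $3^{-n}$, as in~\cite{BG}. Taking $p=\frac12$ and $p_k=2^{-k-3}$ gives \emph{unconstrained} orientations, those of $\cB_{\ell,m}$ with $n$ edges having weight $2^{\ell+m}8^{-n}$.
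\end{remark}

\begin{remark}\label{rk:walk}
A \emph{tandem walk} has steps $(1,-1)$ and $(-i,j)$ with $i,j\geq0$. By~\cite{KMSW}, in the form given in~\cite[Proposition~1]{FH}, $\cB_{\ell,m}$ is in bijection with tandem walks in $\mathbb{N}^2$ from $(0,\ell-1)$ to $(m-1,0)$. Vertices other than $s,t$ become steps $(1,-1)$, and inner faces of degree $k+2$ become steps $(-i,j)$ with $i+j=k$. Give probability $p$ to the step $(1,-1)$ and $p_{i+j}$ to the step $(-i,j)$. Appending a last step $(1,-1)$, we see that $G_{\ell,m}$ is the probability that the random walk started at $(0,\ell-1)$ first leaves $\mathbb{N}^2$ at $(m,-1)$. In particular $G_{\ell,m}\leq1$. The second condition in~\eqref{eq:crit} says that this walk has no drift.
\end{remark}

\section{Decomposition using minimal geodesics}\label{sec:min}

\subsection{Minimal marked orientations}
A \emph{marked orientation} is a pair $(B,P)$, where $B$ is a plane bipolar orientation and $P$ is a directed path from $s$ to $t$. A \emph{lens} is a directed path that joins two distinct vertices of $P$, has no other vertex and no edge on $P$, and has the same length as the portion of $P$ between its ends. It lies either on the left or on the right of $P$. We call $(B,P)$ \emph{minimal} if $P$ is a geodesic and has no left lens.

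Reversing the edges of $P$ gives an orientation whose outdegrees do not depend on $P$, and it turns a left lens into a clockwise cycle. Our notion is thus the analogue, among geodesics, of minimality for orientations with prescribed outdegrees~\cite{Fe}. Left lenses play the role that Z-patterns have in~\cite{FH}.

\begin{lemma}\label{lem:min}
For every plane bipolar orientation $B$, there is a unique path $P$ such that $(B,P)$ is minimal.
\end{lemma}
\begin{proof}
Take a geodesic with as few inner faces as possible on its left. It has no left lens, since rerouting it through such a lens would decrease this number.

Now let $P\neq Q$ be two geodesics. They meet their common vertices in the same order, and after the same numbers of steps. Take two consecutive common vertices between which $P$ and $Q$ differ. The two portions have the same length, and one of them starts on the left of the other. It is then a left lens for the other geodesic. Hence $(B,P)$ and $(B,Q)$ are not both minimal.
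\end{proof}

\subsection{The cutting bijection and its specialization}
For $(B,P)$ a marked orientation, let $B_1$ (resp. $B_2$) be the part of $B$ weakly on the left (resp. right) of $P$.

\begin{lemma}\label{lem:cut}
The mapping $(B,P)\mapsto(B_1,B_2)$ is a bijection from marked orientations with $B\in\cB_{\ell,m}$ and $P$ of length $k$, to $\cB_{\ell,k}\times\cB_{k,m}$. We have $w(B)=p^{-k}w(B_1)w(B_2)$. Moreover, $(B,P)$ is minimal if and only if $P$ is the only geodesic of $B_1$ and is a geodesic of $B_2$.
\end{lemma}
\begin{proof}
Both pieces are acyclic and contain $P$, and a vertex not on $P$ keeps all its edges. Hence they are bipolar. Conversely, glue $B_1\in\cB_{\ell,k}$ to $B_2\in\cB_{k,m}$ along a path $P=(u_0,\ldots,u_k)$. A non-empty directed path from $u_i$ to $u_j$ within one piece has $j>i$, as the piece is acyclic. A directed cycle that is not within one piece would split into such paths, so there is none. The glued map is thus bipolar. The relation on weights holds because $k+1$ vertices are shared.

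If $P$ is a geodesic of $B$, it is a geodesic of both pieces. If it is a geodesic of both pieces, then any directed path from $u_i$ to $u_j$ within one piece has length at least $j-i$. Splitting a path from $s$ to $t$ at its visits to $P$, we conclude that $P$ is a geodesic of $B$. Finally, when $P$ is a geodesic, a left lens gives a second geodesic of $B_1$, and a second geodesic of $B_1$ contains a left lens.
\end{proof}

\begin{theo}\label{theo:exact}
For $h\geq1$, the matrix $\mathbf{G}_h=(G_{i,j})_{1\leq i,j\leq h}$ is invertible, and for all $\ell,m\geq1$,
\[
\sum_{B\in\cB_{\ell,m},\ D(B)\leq h}w(B)\;=\;\sum_{i,j=1}^hG_{\ell,i}\,(\mathbf{G}_h^{-1})_{i,j}\,G_{j,m}.
\]
\end{theo}
\begin{proof}
Let $p^kU_{\ell,k}$ be the total weight of the elements of $\cB_{\ell,k}$ whose right boundary is the only geodesic. Let $V_{k,m}$ be the total weight of the elements of $\cB_{k,m}$ whose left boundary is a geodesic. By Lemmas~\ref{lem:min} and~\ref{lem:cut}, the elements of $\cB_{\ell,m}$ with $D=k$ have total weight $U_{\ell,k}V_{k,m}$. In particular $G_{\ell,m}=\sum_kU_{\ell,k}V_{k,m}$.

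A geodesic is not longer than either boundary, so $U_{\ell,k}=0$ for $k>\ell$ and $V_{k,m}=0$ for $k>m$. The orientation reduced to a path shows that $U_{k,k}$ and $V_{k,k}$ are positive. Hence the $h\times h$ truncations $\mathbf{U}_h,\mathbf{V}_h$ are invertible, and $\mathbf{G}_h=\mathbf{U}_h\mathbf{V}_h$. By triangularity again, the row $(G_{\ell,i})_{i\leq h}$ equals $(U_{\ell,k})_{k\leq h}\mathbf{V}_h$, and the column $(G_{j,m})_{j\leq h}$ equals $\mathbf{U}_h(V_{k,m})_{k\leq h}$. The right-hand side is therefore $\sum_{k\leq h}U_{\ell,k}V_{k,m}$.
\end{proof}

\section{Link to harmonic polynomials}\label{sec:gram}

We now use Remark~\ref{rk:walk} to write $(G_{\ell,m})$ as a Gram matrix. Other exact expressions for tandem walks are given in~\cite{BFR}, from which we borrow the separation of variables~\eqref{eq:sep}. Integrating along a curve where the kernel vanishes is classical for quadrant walks~\cite{FIM}.

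\subsection{The kernel curve}
In this section only, each inner face gets an additional weight $\sigma\in[0,1]$. We set
\[
S(x,y)=\frac{p}{xy}+\sigma\sum_{i,j\geq0}p_{i+j}x^jy^i,\qquad I(x)=\frac px+x-\sigma\sum_{k\geq0}p_kx^{k+1},\qquad\Phi(x)=S(x,\bar x)-1.
\]
The series converge in a neighbourhood of the closed unit disk, and we have
\begin{equation}\label{eq:sep}
I(y)-I(x)=(x-y)\big(S(x,y)-1\big),\qquad\text{hence}\qquad\Im I(x)=-\Phi(x)\Im x.
\end{equation}
By~\eqref{eq:crit}, for $0<\rho\leq1$,
\begin{equation}\label{eq:radial}
\partial_\rho\Phi(\rho e^{\ii\theta})\leq-2p(\rho^{-3}-1)\leq-6p(1-\rho).
\end{equation}
Moreover $\Phi(\rho e^{\ii\theta})\geq p\rho^{-2}-2$, and $\Phi(e^{\ii\theta})\leq0$. Hence $\rho\mapsto\Phi(\rho e^{\ii\theta})$ has a unique zero $\rho(\theta)$ in $(0,1]$. This zero is at least $\sqrt{p/2}$, and is continuous in $(\sigma,\theta)$. We let $\Lambda$ be the closed curve $\theta\mapsto\rho(\theta)e^{\ii\theta}$, which is symmetric under conjugation. We let $\Lambda^+$ be its upper half, and $\Omega$ its interior. Note that $\Phi>0$ on $\Omega\setminus\{0\}$, and that $E:=I(x)$ is real for $x\in\Lambda$. We write $\omega=e^{2\ii\pi/3}$.

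\begin{lemma}\label{lem:curve}
We have $\rho(\theta)<1$, except when $\sigma=1$ and $e^{\ii\theta}=1$ (or $e^{\ii\theta}=\pm1$ for bipartite weights). Away from these exceptions, $\rho$ is real-analytic in $(\sigma,\theta)$. For $\sigma=1$,
\begin{equation}\label{eq:cubic}
I(x)=I(1)-\tau(x-1)^3+O\big((x-1)^4\big)\qquad\text{with }\tau>0,
\end{equation}
and near $1$ the curve $\Lambda$ consists of two regular analytic arcs, leaving $1$ in the directions $\omega$ and $\bar\omega$. For all $\sigma$, the function $\theta\mapsto E$ is strictly decreasing on $[0,\pi]$.
\end{lemma}
\begin{proof}
We have $\Phi(e^{\ii\theta})=0$ only if $\sigma=1$ and $\cos((j-i)\theta)=1$ whenever $p_{i+j}>0$. As $p_k>0$ for some $k\geq1$, this gives the first claim. The second follows from~\eqref{eq:radial} and the implicit function theorem.

For $\sigma=1$, the conditions~\eqref{eq:crit} give $I'(1)=I''(1)=0$, and $I'''(1)\leq-6p$. This is~\eqref{eq:cubic}. Near $1$, the set $\{\Im I=0\}$ thus consists of six regular analytic arcs leaving $1$ in the directions $e^{\ii k\pi/3}$. The only non-real ones within the unit disk have directions $\omega$ and $\bar\omega$.

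For $0<\theta<\pi$, by~\eqref{eq:sep} and~\eqref{eq:radial}, the gradient of $\Im I$ does not vanish at $\rho(\theta)e^{\ii\theta}$. Hence $I'\neq0$ there, and $\partial_\theta E\neq0$. By continuity, the sign of $\partial_\theta E$ is the same as for $\sigma=0$, where $E=2\sqrt p\cos\theta$.
\end{proof}

We regard $\mathrm{d}E$ as a positive measure on $\Lambda^+$. For real functions on $\Lambda^+$ we set
\[
\langle f,g\rangle=\frac1{\pi p}\int_{\Lambda^+}fg\,\frac{\mathrm{d}E}{\Im x},\qquad\text{and}\qquad v_\ell(x)=\Im x^{\ell+1}\quad(\ell\geq-1).
\]
Note that $|v_\ell|\leq\min(1,(\ell+1)\Im x)$.

\begin{lemma}\label{lem:cauchy}
Let $q$ be a real polynomial with $q(0)=0$. For $y\in\Omega\setminus\{0\}$,
\begin{equation}\label{eq:cauchy}
q(y)=\frac1\pi\int_{\Lambda^+}\frac{\Im q(x)}{I(y)-E}\dd E,
\end{equation}
and
\begin{equation}\label{eq:point}
|q(y)|^2\leq\frac{p\,\|\Im q\|^2}{\Phi(y)}.
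\end{equation}
\end{lemma}
\begin{proof}
We first check that $I(y)$ is not in the segment $I(\Lambda)=[I(-\rho(\pi)),I(\rho(0))]$. For non-real $y$ this follows from~\eqref{eq:sep}. For real $y$, it holds because $I'=-\Phi<0$ on $(-\rho(\pi),0)$ and on $(0,\rho(0))$.

Hence $I-I(y)$ has winding number $0$ along $\Lambda$. It has one simple pole in $\Omega$, so $y$ is its only zero there. The residue theorem gives
\[
\frac1{2\ii\pi}\oint_\Lambda\frac{q(x)I'(x)}{I(x)-I(y)}\dd x=q(y)-q(0),
\]
and grouping conjugate points gives~\eqref{eq:cauchy}. Taking imaginary parts in the case $q(x)=x$, and using~\eqref{eq:sep}, we find
\[
\frac1\pi\int_{\Lambda^+}\frac{\Im x}{|I(y)-E|^2}\dd E=\frac1{\Phi(y)}
\]
for non-real $y$, hence for all $y$ by continuity. Then~\eqref{eq:point} follows from~\eqref{eq:cauchy} by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The law of $D$ as a projection}

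\begin{prop}\label{prop:gram}
For $\sigma=1$ and $\ell,m\geq1$, we have $\langle v_\ell,v_m\rangle=G_{\ell,m}$ and $\langle v_0,v_m\rangle=0$.
\end{prop}
\begin{proof}
Fix $m\geq1$, and let $\sigma$ be arbitrary for now. Define real polynomials $A_i$ (with $A_i=0$ for $i<0$) and numbers $W(i,j)$ (for $i\in\mathbb{Z}$ and $j\geq-1$) by
\[
\sum_{i\geq0}A_i(E)y^i=\frac{p}{y(I(y)-E)},\qquad W(i,j)=\big\langle A_i(E)v_{j+1}-A_{i-1}(E)v_j,\ v_m\big\rangle.
\]
As $A_0=1$, we have $W(0,\ell-1)=\langle v_\ell,v_m\rangle$. Clearly $W(i,j)=0$ for $i<0$. By~\eqref{eq:cauchy} with $q(x)=x^{m+1}$, we have $\sum_iW(i,-1)y^i=y^m$, i.e., $W(i,-1)=\mathbf{1}_{i=m}$. The case $i=0$ gives $\langle v_0,v_m\rangle=0$.

For $x\in\Lambda^+$, let $\alpha_i=xA_i(E)-A_{i-1}(E)$. By~\eqref{eq:sep} we have $(S(x,y)-1)\sum_i\alpha_iy^i=p/y$. For $i,j\geq0$, we extract the coefficient of $y^i$, multiply it by $x^{j+1}$, and take the scalar product of the imaginary part with $v_m$. This gives
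\begin{equation}\label{eq:rec}
W(i,j)=p\,W(i+1,j-1)+\sigma\sum_{i',j'\geq0}p_{i'+j'}W(i-i',j+j').
\end{equation}
Let $\widetilde W(i,j)\in[0,1]$ be the total weight of tandem walks from $(i,j)$ stopped when they first leave $\mathbb{N}^2$, and doing so at $(m,-1)$. It satisfies the same recurrence, with the same boundary values.

Fix $\delta\in(p,\sqrt p)$. For $\sigma=0$ and $E\in I(\Lambda)$, the zeros of $y(I(y)-E)=p-Ey+y^2$ have modulus $\sqrt p$. Hence, for $\sigma$ small, $|y(I(y)-E)|$ is bounded below for $|y|\leq\delta$ and $E\in I(\Lambda)$. This gives $A_i(E)=O(\delta^{-i})$ uniformly in $E$, so that $M:=\sup_{i,j\geq0}\delta^i|W(i,j)-\widetilde W(i,j)|$ is finite. By~\eqref{eq:rec} we have $M\leq(p/\delta+\sigma)M$. Thus $M=0$ for $\sigma$ small, and
\[
\langle v_\ell,v_m\rangle=\widetilde W(0,\ell-1).
\]

It remains to extend this identity to $\sigma=1$. By Remark~\ref{rk:walk}, the right-hand side is a power series in $\sigma$ with non-negative coefficients that sum to $G_{\ell,m}$. The left-hand side is real-analytic on $(0,1)$ by Lemma~\ref{lem:curve}, since $v_\ell v_m/\Im x$ is a polynomial in $x,\bar x$. It is continuous at $\sigma=1$, since $x$ and the monotone function $E$ converge uniformly in $\theta$ as $\sigma\to1$. The two sides therefore agree at $\sigma=1$.
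\end{proof}

From now on $\sigma=1$. Let $\cV_h$ be the span of $v_0,\ldots,v_h$, i.e., the space of functions $\Im q$ with $q$ a real polynomial of degree at most $h+1$. Let $\Pi_h$ be the orthogonal projection on $\cV_h$. The right-hand side in Theorem~\ref{theo:exact} is the usual expression of a projection in terms of a Gram matrix. As $v_0$ is orthogonal to all the other $v_\ell$, we obtain:

\begin{corollary}\label{coro:proj}
For $\ell,m,h\geq1$ with $G_{\ell,m}>0$, we have $\displaystyle\PP_{\ell,m}(D\leq h)=\frac{\langle\Pi_hv_\ell,v_m\rangle}{\langle v_\ell,v_m\rangle}$.
\end{corollary}

\section{Limit law using the corner of the kernel curve}\label{sec:limit}

\subsection{Statement of the limit law}
Let $\chi$ be the conformal map from the exterior of $\Lambda$ to the exterior of the unit disk, with $\chi(\infty)=\infty$ and $\chi'(\infty)>0$. It commutes with conjugation and extends to a homeomorphism of the closures, with $\chi(1)=1$. It also extends analytically across the analytic part of $\Lambda$.

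The exterior of $\Lambda$ has a corner of angle $4\pi/3$ at $1$. We use the following theorem of Warschawski~\cite[Theorem~3.9]{Pom}: if a conformal map $f$ of the disk sends a boundary point $z_0$ to a corner of angle $\pi\alpha\in(0,2\pi]$ formed by two Dini-smooth arcs, then $(f(z)-f(z_0))/(z-z_0)^\alpha$ and $f'(z)/(z-z_0)^{\alpha-1}$ have finite non-zero limits at $z_0$. It gives a constant $\gamma>0$ such that
\begin{equation}\label{eq:chi}
\chi(x)-1\sim\gamma\,(x-1)^{3/4}\qquad\text{and}\qquad\chi'(x)=O\big(|x-1|^{-1/4}\big)\qquad\text{as }x\to1.
\end{equation}
We set
\[
\kappa=\frac{27}{256}\,\gamma^4,
\]
and we write $\Gam(\alpha)$ for the law of density $y^{\alpha-1}e^{-y}/\Gamma(\alpha)$ on $(0,\infty)$.

\begin{theo}\label{theo:limit}
Let $\ell,m\to\infty$, with $\ell/m$ bounded away from $0$ and $\infty$, and with $\ell-m$ even if the weights are bipartite. Then $G_{\ell,m}>0$ eventually, and under $\PP_{\ell,m}$,
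\[
\kappa\,D^4\Big(\frac1{\ell^3}+\frac1{m^3}\Big)\longrightarrow\Gam(2)\qquad\text{in law}.
\]
We have $\kappa=\frac14$ for triangulations, and $\kappa=\frac{3\sqrt3}{8}(3-2\sqrt2)$ for unconstrained orientations.
\end{theo}

We prove this in Section~\ref{sec:proof}, after describing the limit of the spaces $\cV_h$.

\subsection{The limit spaces}
Let $\cH$ be the real Hilbert space $L^2((0,\infty),r\dd r)$. For $v\in\cH$ and $u\in L^2((0,\infty),\mathrm{d}b/b)$, consider the Mellin transforms
\[
v^*(z)=\int_0^\infty v(r)r^{z-1}\dd r,\qquad\hat u(z)=\int_0^\infty u(b)b^{-z}\dd b,
\]
both defined in the $L^2$ sense on the line $\Re z=1$. Let
\[
\mu(z)=\frac{\sin(\pi z/3)\,\Gamma(z)}{\Gamma(\frac{4-z}3)}=\frac{3^{z-1/2}}{2}\cdot\frac{\Gamma(\frac{1+z}3)\,\Gamma(\frac{2+z}3)}{\Gamma(\frac{3-z}3)\,\Gamma(\frac{4-z}3)},
\]
where the second form comes from the triplication and reflection formulas. It shows that $|\mu|=\sqrt3/2$ on $\Re z=1$, and that $1/\mu$ is analytic with polynomial growth in the strip $0\leq\Re z\leq1$. By Plancherel's theorem, the relation $v^*=\mu\hat u$ defines a bijection $\cU:v\mapsto u$ from $\cH$ to $L^2(\mathrm{d}b/b)$, and
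\begin{equation}\label{eq:iso}
\langle v,v'\rangle_\cH=\frac34\int_0^\infty(\cU v)(b)\,(\cU v')(b)\,\frac{\mathrm{d}b}b.
\end{equation}
For $a>0$, the function $e_a(r)=\Im e^{a\omega r}$ satisfies $e_a^*(z)=\sin(\pi z/3)\Gamma(z)a^{-z}$. Therefore
\begin{equation}\label{eq:Uea}
(\cU e_a)(b)=3a^{-4}b^3e^{-(b/a)^3}.
\end{equation}

We now fix $\beta>0$, and we set
\[
\cH_\beta=\{v\in\cH:\ \cU v=0\text{ a.e. on }(\beta,\infty)\},\qquad\eta=4(\beta/3)^{3/4}.
\]
The next two lemmas form a Paley--Wiener theorem for $\cH_\beta$. We call an entire function \emph{real} if its Taylor coefficients are real, and we let $\cW$ be the closed wedge $\{|\arg(-\zeta)|\leq\pi/3\}$. We use the Phragm\'en--Lindel\"of principle in the following form: a function of exponential type in a half-plane, continuous up to the boundary, is bounded as soon as it is bounded on the boundary and on a half-line orthogonal to it. The letters $c,C$ denote positive constants that may change from line to line.

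\begin{lemma}\label{lem:synth}
Let $u$ be a smooth real function with compact support in $(0,\beta)$. There is a real entire function $F$ such that $(\cU^{-1}u)(r)=\Im F(\omega r)$ and, for every $N$,
\begin{equation}\label{eq:decay}
|F(\zeta)|\leq\frac{C_N}{(1+|\zeta|)^N}\quad\text{for }\zeta\in\cW,\qquad|F(\zeta)|\leq\frac{C_N\,e^{\eta\Re\zeta^{3/4}}}{(1+|\zeta|)^N}\quad\text{for }\zeta\notin\cW.
\end{equation}
\end{lemma}
\begin{proof}
We take the following mixture of Wright's generalized Bessel functions~\cite{Wr}:
\[
F(\zeta)=\sum_{n\geq0}\frac{\hat u(-n)}{n!\,\Gamma(\frac{4+n}3)}\,\zeta^n.
\]
We have $|\hat u(-n)|\leq C\beta_1^n$ for some $\beta_1<\beta$. By Stirling's formula, $F$ is entire and $|F(\zeta)|\leq C\exp(\eta'|\zeta|^{3/4})$ for any $\eta'>4(\beta_1/3)^{3/4}$, in particular for some $\eta'<\eta$.

We claim that, for every $\lambda>0$ and $\zeta\in\cW\setminus\{0\}$,
\begin{equation}\label{eq:MB}
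F(\zeta)=\frac1{2\ii\pi}\int_{\Re z=\lambda}R(z)\,\hat u(z)\,(-\zeta)^{-z}\dd z,\qquad\text{where }R(z)=\frac{\Gamma(z)}{\Gamma(\frac{4-z}3)}.
\end{equation}
In any vertical strip, $|R(z)|e^{\pi|\Im z|/3}$ grows at most polynomially, while $\hat u$ decreases faster than any power. The integral is thus independent of $\lambda$, continuous on $\cW\setminus\{0\}$, and analytic inside. It is enough to check~\eqref{eq:MB} for $\zeta<0$. To do so, we move the line to $\Re z=-\frac12-3k$. The residues give a partial sum of $F$. The remaining integral tends to $0$ as $k\to\infty$, because $|R(z-3k)|\leq|R(z)|/((3k)!\,k!)$ and $|\hat u(z-3k)|\leq C\beta^{3k}$ for $\Re z=-\frac12$. This proves the claim.

Applying~\eqref{eq:MB} with $\lambda=1$ at $\omega r$ and $\bar\omega r$, we see that $r\mapsto\Im F(\omega r)$ has Mellin transform $\mu\hat u$. Taking $\lambda=N$ gives the first bound in~\eqref{eq:decay}. Finally, for every $N$, the function $k\mapsto(1+k)^NF(k^{4/3})e^{-\eta k}$ has exponential type in $\Re k\geq0$, and is bounded on the imaginary axis and on the positive axis. It is thus bounded, which gives the second bound.
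\end{proof}

\begin{lemma}\label{lem:PW}
Let $F$ be a real entire function with $|F(\zeta)|\leq C\exp(\eta|\zeta|^{3/4})$. Assume that $v(r):=\Im F(\omega r)$ is in $\cH$, and that
\begin{equation}\label{eq:limcauchy}
F(-y)=\frac3\pi\int_0^\infty\frac{v(r)\,r^2}{y^3+r^3}\dd r\qquad\text{for all }y>0.
\end{equation}
Then $v\in\cH_\beta$.
\end{lemma}
\begin{proof}
As $v\in\cH$ is bounded near $0$, the integral $v^*(z)$ converges absolutely for $0<\Re z<1$. Hence $\Psi:=v^*/\mu$ is analytic in this strip, with polynomial growth in closed substrips.

We first extend $\Psi$ to the left. By~\eqref{eq:limcauchy}, the Cauchy--Schwarz inequality gives $|F(-y)|\leq C/y$, and Fubini's theorem gives $\int_0^\infty F(-y)y^{z-1}\dd y=v^*(z)/\sin(\pi z/3)$. With the reflection formula, this becomes
\[
\Psi(z)=\Gamma(1-z)\,\Gamma\big(\tfrac{4-z}3\big)\cdot\frac1{2\ii\pi}\int F(\zeta)\,\zeta^{z-1}\dd\zeta.
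\]
The contour comes from $-\infty$ below the negative axis, follows a circle $|\zeta|=\varrho$ counterclockwise, and returns to $-\infty$ above the axis. This formula extends $\Psi$ to $\Re z<1$. For $n:=-\Re z\geq-\frac12$ and any $\varrho\geq1$, it gives
\[
|\Psi(z)|\leq C\,\Gamma(1+n)\,\Gamma\big(\tfrac{4+n}3\big)\,\varrho^{-n}e^{\eta\varrho^{3/4}}e^{\pi|\Im z|}.
\]
We take $\eta\varrho^{3/4}=4n/3$ for large $n$, and $\varrho=1$ otherwise. Since $3(\eta/4)^{4/3}=\beta$, Stirling's formula yields $|\Psi(z)|\leq C(2+n)^C\beta^ne^{\pi|\Im z|}$. As $\Psi$ has polynomial growth on $\Re z=\frac12$, the Phragm\'en--Lindel\"of principle applies to $\Psi(z)\beta^z(2-z)^{-C}$ for $C$ large, and gives
\begin{equation}\label{eq:Psi}
|\Psi(z)|\leq C\,|2-z|^C\beta^{-\Re z}\qquad\text{for }\Re z\leq\tfrac12.
\end{equation}

Now let $\psi$ be a smooth real function with compact support in $[\beta_2,\infty)$, where $\beta_2>\beta$. Integration by parts gives $|\hat\psi(2-z)|\leq C_N|2-z|^{-N}\beta_2^{\Re z}$ for $\Re z\leq1$ and all $N$. Hence
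\[
J=\frac1{2\ii\pi}\int_{\Re z=\lambda}\Psi(z)\,\hat\psi(2-z)\dd z
\]
does not depend on $\lambda<1$. Letting $\lambda\to-\infty$ and using~\eqref{eq:Psi}, we get $J=0$. When $\lambda\to1$, we have $r^\lambda v\to rv$ in $L^2(\mathrm{d}r/r)$, so that $v^*(\lambda+\ii\,\cdot)\to v^*(1+\ii\,\cdot)$ in $L^2$. Plancherel's theorem then gives $J=\int_0^\infty(\cU v)\,\psi\dd b/b$. Thus $\cU v$ vanishes on $(\beta,\infty)$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:limit}}\label{sec:proof}
Until Section~\ref{sec:bip}, we assume that the weights are not bipartite, so that $1$ is the only corner of $\Lambda$.

\subsubsection{Reduction to two approximation properties}
Let $x(r)$, for $0\leq r\leq r_0$, be the arc-length parametrization of $\Lambda^+$ starting at $1$. By Lemma~\ref{lem:curve} and compactness,
\begin{equation}\label{eq:arc}
x(r)=1+\omega r+O(r^2),\quad|x(r)-1|\geq cr,\quad|x(r)|\leq e^{-cr},\quad I(1)-I(x(r))\geq cr^3.
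\end{equation}
The scalar product has density $\varpi(r)=|I'(x(r))|/(\pi p\Im x(r))$ with respect to $\mathrm{d}r$. This density is bounded near $r_0$, since $\Lambda$ crosses the real axis orthogonally there, at a point where $I'=-\Phi=0$. With~\eqref{eq:cubic}, we get
\[
\varpi(r)\leq Cr,\qquad\varpi(r)\sim c_0r\ \text{ as }r\to0,\qquad\text{where }c_0=\frac{2\sqrt3\,\tau}{\pi p}.
\]
For $f$ a function on $\Lambda^+$, we define
\[
(T_mf)(r)=f\big(x(r/m)\big)\sqrt{\frac{m\,\varpi(r/m)}{c_0r}}\quad\text{for }0<r<mr_0,
\]
and $(T_mf)(r)=0$ for $r\geq mr_0$. The square root is bounded, and tends to $1$ uniformly on bounded sets as $m\to\infty$. We have
\begin{equation}\label{eq:T}
\langle f,g\rangle=c_0m^{-2}\langle T_mf,T_mg\rangle_\cH.
\end{equation}

It is enough to prove the theorem when $\ell/m\to a\in(0,\infty)$. By~\eqref{eq:arc} and dominated convergence, $T_mv_\ell\to e_a$ and $T_mv_m\to e_1$ in $\cH$. With Proposition~\ref{prop:gram}, \eqref{eq:iso} and~\eqref{eq:Uea}, this gives
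\begin{equation}\label{eq:Gasym}
G_{\ell,m}\sim\frac{9c_0}{4m^2}\cdot\frac{a^{-4}}{(1+a^{-3})^2}.
\end{equation}

Let $h=\lfloor\eta m^{3/4}/\gamma\rfloor$, so that $D\leq h$ if and only if $\kappa D^4\leq\beta^3m^3$. We will prove that $T_m\cV_h$ converges to $\cH_\beta$ in the sense of Mosco~\cite{Mo}, which means the following:

\smallskip
{\bf (A)}: if a bounded sequence $f_m\in T_m\cV_h$ converges weakly along a subsequence, then its limit is in $\cH_\beta$;

\smallskip
{\bf (B)}: every element of $\cH_\beta$ is the strong limit of a sequence $f_m\in T_m\cV_h$.
\smallskip

Assume (A) and (B). Let $Q_m$ and $Q$ be the orthogonal projections of $\cH$ on $T_m\cV_h$ and $\cH_\beta$. For $f\in\cH$, any weak subsequential limit $g$ of $Q_mf$ is in $\cH_\beta$ by (A), and $f-g$ is orthogonal to $\cH_\beta$ by (B). Hence $Q_mf\to Qf$ weakly. By Corollary~\ref{coro:proj}, \eqref{eq:T}, \eqref{eq:iso} and~\eqref{eq:Uea},
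\[
\PP_{\ell,m}(D\leq h)\longrightarrow\frac{\langle Qe_a,e_1\rangle_\cH}{\langle e_a,e_1\rangle_\cH}=\frac{\int_0^\beta b^5e^{-(1+a^{-3})b^3}\dd b}{\int_0^\infty b^5e^{-(1+a^{-3})b^3}\dd b}=\int_0^{(1+a^{-3})\beta^3}ye^{-y}\dd y.
\]
As $\beta>0$ is arbitrary, this is the claimed convergence.

\subsubsection{Proof that (A) holds}
Write $f_m=T_m\Im q_m$, with $q_m$ a real polynomial of degree at most $h+1$ and $q_m(0)=0$. Let $v$ be the weak limit. By~\eqref{eq:T} we have $\|\Im q_m\|\leq C/m$. Integrating~\eqref{eq:radial} gives $\Phi\geq c/m^2$ on the shrunk curve $(1-\frac1m)\Lambda$. By~\eqref{eq:point}, we thus have $|q_m|\leq C$ on this curve, hence also inside it. Outside it, the maximum principle gives the Bernstein--Walsh bound
\[
|q_m(x)|\leq C\,\Big|\chi\Big(\frac{x}{1-1/m}\Big)\Big|^{h+1}.
\]
By~\eqref{eq:chi}, the polynomials $\zeta\mapsto q_m(1+\zeta/m)$ are therefore locally uniformly bounded on $\mathbb{C}$. Along a further subsequence, they converge locally uniformly to a real entire function $F$, with
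\[
|F(\zeta)|\leq C\exp\big(\eta|\zeta+1|^{3/4}\big)\leq Ce^\eta\exp\big(\eta|\zeta|^{3/4}\big).
\]
Then $f_m(r)\to\Im F(\omega r)$ uniformly on bounded sets, so that $v(r)=\Im F(\omega r)$.

Fix $y>0$. By~\eqref{eq:cauchy} and~\eqref{eq:T}, for $m>y$,
\[
q_m(1-y/m)=c_0p\,\langle f_m,T_mg_m\rangle_\cH,\qquad\text{where }g_m(x)=\frac{m^{-2}\Im x}{I(1-y/m)-I(x)}.
\]
By~\eqref{eq:cubic} and~\eqref{eq:arc}, $T_mg_m$ converges pointwise to $\frac{\sqrt3}{2\tau}\cdot\frac{r}{y^3+r^3}$, and is dominated by a multiple of this function. It thus converges in $\cH$. Since $c_0p\sqrt3/(2\tau)=3/\pi$, we obtain~\eqref{eq:limcauchy} in the limit. Lemma~\ref{lem:PW} gives $v\in\cH_\beta$.

\subsubsection{Proof that (B) holds}
By density, it is enough to approximate $\cU^{-1}u$, for $u\neq0$ smooth with compact support in $(0,\beta)$. Let $F$ be given by Lemma~\ref{lem:synth}. Choose $\zeta_0<0$ with $F(\zeta_0)\neq0$, and let $\widetilde F(\zeta)=(\zeta-\zeta_0)F(\zeta)$. The extra factor will be divided out at the end, in order to gain decay. As $\widetilde F$ also satisfies~\eqref{eq:decay}, the function $g(k)=\widetilde F(k^{4/3})e^{-\eta k}$ decreases faster than any power in $\Re k\geq0$. Outside $\Lambda$ we have $\Re(1-1/\chi)>0$, so we can define
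\[
\varphi_m(x)=\chi(x)^h\,g\Big(\frac{m^{3/4}}{\gamma}\Big(1-\frac1{\chi(x)}\Big)\Big).
\]
This function is analytic outside $\Lambda$, with a pole of order at most $h$ at infinity. As in the construction of Faber polynomials, we let $\tilde q_m$ be its polynomial part at infinity. It is real, it has degree at most $h$, and
\begin{equation}\label{eq:faber}
\tilde q_m(x)=\frac1{2\ii\pi}\oint_{(1+\frac1m)\Lambda}\frac{\varphi_m(x')}{x'-x}\dd x'\qquad\text{for }x\in\overline\Omega.
\end{equation}

We now estimate the integrand. The function $\rho(\theta)$ is Lipschitz, since the direction $\omega$ is not radial at $1$. Hence $x\mapsto|x|/\rho(\arg x)$ is Lipschitz, and the curve $(1+\epsilon)\Lambda$ is at distance at least $c\epsilon$ from $\overline\Omega$. By~\eqref{eq:chi}, we thus have $|\chi'|\leq C\epsilon^{-1/4}$ on this curve, for $0<\epsilon\leq1$. Integrating along rays, we get $|\chi|\leq1+Cm^{-3/4}$ on the contour of~\eqref{eq:faber}, so that $|\chi|^h\leq C$ there. By~\eqref{eq:chi} and compactness, we also have $|1-1/\chi(x')|\geq c|x'-1|^{3/4}$ there. In the variables $\zeta=m(x-1)$ and $\zeta'=m(x'-1)$, we obtain $|\zeta'-\zeta|\geq c$, and
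\[
|\varphi_m(x')|\leq\frac{C_N}{(1+|\zeta'|)^N},\qquad\frac1{|\zeta'-\zeta|}\leq C\,\frac{1+|\zeta'|}{1+|\zeta|}.
\]
The upper half of the contour is parametrized by arc-length as $\zeta'=1+(m+1)\big(x(\frac{r}{m+1})-1\big)$, and $1+|\zeta'|\geq c(1+r)$ by~\eqref{eq:arc}. It follows that
\begin{equation}\label{eq:qbound}
|\tilde q_m(x)|\leq\frac{C}{1+m|x-1|}\qquad\text{for }x\in\overline\Omega.
\end{equation}

For fixed $r$, we have $\zeta'\to1+\omega r$, and $\varphi_m(x')\to\widetilde F(1+\omega r)$ by~\eqref{eq:chi}. Let $x_m\in\overline\Omega$ be such that $m(x_m-1)\to\zeta$, so that $\zeta\in\cW$. Dominated convergence gives
\begin{equation}\label{eq:qconv}
\tilde q_m(x_m)\longrightarrow\frac1{2\ii\pi}\int_{\partial(1+\cW)}\frac{\widetilde F(\zeta')}{\zeta'-\zeta}\dd\zeta'=\widetilde F(\zeta).
\end{equation}
The last equality is Cauchy's formula. It applies because $\Re\zeta^{3/4}$ is bounded on $(1+\cW)\setminus\cW$, so that $\widetilde F$ decreases faster than any power in $1+\cW$.

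As $\widetilde F$ changes sign at $\zeta_0$, by~\eqref{eq:qconv} the polynomial $\tilde q_m$ has, for large $m$, a real zero $1+\zeta_m/m$ with $\zeta_m\to\zeta_0$. Let
\[
q_m(x)=\frac{\tilde q_m(x)}{m(x-1)-\zeta_m},
\]
which is a real polynomial of degree less than $h$. On $\Lambda$, the denominator has modulus at least $c(1+m|x-1|)$ for large $m$, by~\eqref{eq:arc}. Hence~\eqref{eq:qbound} and~\eqref{eq:qconv} give
\begin{equation}\label{eq:qfinal}
|q_m(x)|\leq\frac{C}{(1+m|x-1|)^2}\ \text{ on }\Lambda,\qquad q_m\big(x(r/m)\big)\to F(\omega r).
\end{equation}
Since $(1+r)^{-2}$ is in $\cH$, dominated convergence shows that $T_m\Im q_m\to\cU^{-1}u$ in $\cH$. This proves~(B).

\subsubsection{The bipartite case}\label{sec:bip}
Here $I$ is odd, so $\Lambda=-\Lambda$ has a second corner at $-1$. The scalar product is invariant under $x\mapsto-\bar x$, and hence $v_i$ is orthogonal to $v_j$ when $i-j$ is odd. We may assume that $m$ has a fixed parity, and replace $\cV_h$ by the space of functions $\Im q\in\cV_h$ with $q(-x)=(-1)^{m+1}q(x)$. For functions of this parity, the scalar product is twice the integral over the quarter $0\leq\theta\leq\pi/2$ of $\Lambda$. We define $T_m$ using this quarter only. Then~\eqref{eq:arc} still holds, and the right-hand sides of~\eqref{eq:T} and~\eqref{eq:Gasym} are doubled.

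In the proof of (A), the only other change is that the expression of $q_m(1-y/m)$ gets an additional term, from the quarter $\pi/2\leq\theta\leq\pi$. The denominator in~\eqref{eq:cauchy} is bounded below on that quarter, so this term is $O(\|\Im q_m\|)=O(1/m)$.

In the proof of (B), the estimates on $\rho$ and $\chi'$ hold near $-1$ by symmetry, so we obtain $q_m$ satisfying~\eqref{eq:qfinal} as before. We then use $q_m(x)+(-1)^{m+1}q_m(-x)$. The second term is $O(m^{-2})$ on the first quarter, so its contribution has norm $O(1/m)$ in $\cH$.

\subsubsection{The values of $\kappa$}
Let $x_-=-\rho(\pi)$, so that $I'(x_-)=0$ and $\chi(x_-)=-1$. Suppose that $Y$ is analytic outside $\Lambda$, commutes with conjugation, has a simple pole at infinity, and extends continuously to $\Lambda$ with real values and $Y(1)=0$. Subtracting a suitable real multiple of $\chi+1/\chi$ leaves a bounded function that is real on $\Lambda$, hence constant. Thus
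\[
Y=-\frac{Y(x_-)}4\Big(\chi+\frac1\chi-2\Big),\qquad\text{and so}\qquad\gamma^2=-\frac4{Y(x_-)}\,\lim_{x\downarrow1}\frac{Y(x)}{(x-1)^{3/2}}.
\]

For triangulations, $I(x)=1-\frac{(x-1)^3}{3x}$ and $x_-=-\frac12$. We take $Y=(x-1)\sqrt{1-1/x}$, whose cut $[0,1]$ lies in $\overline\Omega$. It is real on $\Lambda$, since $Y^2=3(I(1)-I)\geq0$ there. We have $Y(x_-)=-3\sqrt3/2$. Hence $\gamma^2=8/(3\sqrt3)$ and $\kappa=1/4$.

For unconstrained orientations, set $\xi=x-1$. Then $I=\frac54-Z$ with $Z=\xi^3/(1-\xi^2)$, and $x_-=1-\sqrt3$. The function
\[
X=\frac{\xi}{\sqrt3-\xi}\sqrt{\frac{\xi}{\xi+\sqrt3/2}}
\]
is meromorphic outside $\Lambda$. It satisfies $X^2=Z/(Z+3\sqrt3/2)$, so it is real on $\Lambda$. We have $X^2=1$ only at the three simple poles of $Z$. These are $x=0$, which is in $\Omega$, $x=2$, where $X=1$, and $x=\infty$, where $X=-1$. We can thus take $Y=X/(1+X)$. From $X(x_-)=-1/\sqrt2$ we get $Y(x_-)=-(1+\sqrt2)$. Hence $\gamma^4=32(3-2\sqrt2)/(3\sqrt3)$, which gives the stated value of $\kappa$. This completes the proof of Theorem~\ref{theo:limit}.\qed

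\subsection{Free left boundary, and the question of Borga and Gwynne}
For $\varepsilon\in\{0,1\}$, let $\PP^{(\varepsilon)}_m$ be the distribution on $\bigcup_{\ell\geq1}\cB_{\ell,m}$ proportional to $(\ell+1)^\varepsilon w(B)$; the total mass is finite by~\eqref{eq:tail} below. The case $\varepsilon=1$ amounts to marking a vertex of the left boundary. By Remark~\ref{rk:ex}, for triangulations these are the two Boltzmann distributions of~\cite[Section~1.3.1]{BG}.

\begin{corollary}\label{coro:free}
Under $\PP_m^{(\varepsilon)}$, as $m\to\infty$, the pair $(\kappa D^4/m^3,\ \kappa D^4/\ell^3)$ converges in law to a pair of independent variables, of laws $\Gam(1+\frac\varepsilon3)$ and $\Gam(1-\frac\varepsilon3)$. In particular,
\[
\lim_{A\to\infty}\ \lim_{m\to\infty}\ \PP_m^{(\varepsilon)}\big(A^{-1}m^{3/4}\leq D\leq Am^{3/4}\big)=1,
\]
and for triangulations $\PP_m^{(0)}(D>ym^{3/4})\to e^{-y^4/4}$ for all $y\geq0$.
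\end{corollary}
\begin{proof}
By~\eqref{eq:arc} we have $|v_\ell(x(r))|\leq e^{-c\ell r}$ and $|v_m(x(r))|\leq(m+1)r$. Hence $G_{\ell,m}\leq Cm\int_0^\infty r^2e^{-c\ell r}\dd r$, and by symmetry
\begin{equation}\label{eq:tail}
G_{\ell,m}\leq C\min\big(m/\ell^3,\ \ell/m^3\big).
\end{equation}
By~\eqref{eq:Gasym}, \eqref{eq:tail} and dominated convergence, $\ell/m$ converges in law, with a limit density proportional to $a^{\varepsilon-4}(1+a^{-3})^{-2}$. (In the bipartite case, only the values of $\ell$ with $\ell-m$ even contribute.) Conditionally on $\ell$, the orientation has law $\PP_{\ell,m}$. By Theorem~\ref{theo:limit}, the pair $(\ell/m,\kappa D^4/m^3)$ thus converges to a pair $(a,y)$ with density proportional to
\[
a^{\varepsilon-4}\,y\,e^{-y(1+a^{-3})}.
\]
In the variables $y$ and $y'=y/a^3$, the density is proportional to $(y/y')^{\varepsilon/3}e^{-y-y'}$, as claimed.
\end{proof}

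\begin{remark}
For triangulations, the number $n$ of edges under $\PP_m^{(1)}$ is of order $m^2$~\cite[Section~1.3.1]{BG}, so that $D$ is of order $n^{3/8}$. Theorem~\ref{theo:exact} also holds with formal face-weights, and so it determines the law of $D$ when $n$ is prescribed as well. We have not obtained a limit law under this finer conditioning.
\end{remark}

\end{document}
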